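\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Bhat}{\widehat{B}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\Rbar}{\overline{R}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Ktame}{K^{\rm t}}
\newcommand{\ttame}{t_{\rm t}}
\newcommand{\atame}{a_{\rm t}}
\newcommand{\utame}{u_{\rm t}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\Hhat}{\widehat{\mathrm{H}}}
\DeclareMathOperator{\Gal}{Gal}
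\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}

\title{Bounds for the $p$-part of the groups of connected components
of N\'eron models.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction.}
In this article we bound the $p$-part of the group of connected components of
a N\'eron model, which is the part left out of Edixhoven's classification
\cite{Ed}. We fix a strictly henselian discrete valuation ring $D$ with
fraction field $K$, and we assume that its residue field $k$ is perfect, of
characteristic $p>0$. The field $K$ may have characteristic $0$ or $p$, and
its ramification is not restricted. For an abelian variety $A_K$ of dimension
$g$ we write $A$ for the N\'eron model, $\Phi$ for the group of connected
components of $A_k$, and $t$, $a$, $u$ for the toric, abelian and unipotent
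ranks of $A_k^0$. For each prime $l$, let the $l$-part $\Phi_l$ be isomorphic
to $\bigoplus_i\Z/l^{m_{l,i}}\Z$, with $m_{l,1}\geq m_{l,2}\geq\cdots$. Put
$$
\Phi^{[t]}:=\bigoplus_l\bigoplus_{i>t}\Z/l^{m_{l,i}}\Z,\qquad
F_l(m):=l^{\lfloor m/2\rfloor}+l^{\lceil m/2\rceil}-2 .
$$
Thus $\Phi^{[t]}$ is what remains of $\Phi$ when its $t$ largest invariant
factors are deleted. Products of Tate curves show that those factors admit no
bound. Building on work of Lenstra and Oort \cite{LO} and of Lorenzini
\cite{Lo2}, Edixhoven proved \cite[Thm.~6.1]{Ed} that, for given $t$, $a$ and
$u$, the groups which occur as the prime-to-$p$ part $\Phi_{(p)}$ are exactly
those with
\begin{equation}\label{eq:ed}
\sum_{l\neq p}\sum_{i>t}F_l(m_{l,i})\leq 2u .
\end{equation}
In particular the prime-to-$p$ part of $\Phi^{[t]}$ has order at most $4^u$.

For the $p$-part, \cite[\S7]{Ed} records the expectation that its order is
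bounded in terms of $g$ when $t=0$, and that no such bound was known even for
potentially good reduction. Bounds exist for jacobians \cite{Lo1}. The
exponent is controlled by the theorem of McCallum and of Edixhoven, Liu and
Lorenzini \cite{ELL}. Bosch and Xarles \cite{BX} describe the contribution of
the potential toric part, and there is a $p$-adic formula for $\Phi_p$ in the
semi-stable case (see \cite{Gu}). None of these results bounds the number of
generators of $\Phi_p$ in general, and to our knowledge the question has
remained open.

We answer it by showing that, for every $A_K$ with $u\geq1$,
$$
|\Phi^{[t]}|\leq\bigl(256\,u\log_2(2u)\bigr)^u ,
$$
while $\Phi^{[t]}=0$ if $u=0$. So, as for $\Phi_{(p)}$, there are only
finitely many possibilities for $\Phi^{[t]}$ once $u$ is given, independently
of $t$, $a$, $p$ and $D$. For example, the Tamagawa numbers of
$g$-dimensional abelian varieties with potentially good reduction are bounded
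uniformly over all local fields. The best statement one can hope for is
(\ref{eq:ed}) with the sum taken over all primes. We prove this when the
semi-stable reduction of $A_K$ is ordinary. We do not prove it in general:
our bound is $u^{(1+o(1))u}$ rather than $4^u$. Both results are in
Thm.~\ref{thm:main}. As a consequence, the N\'eron component series of every
abelian variety over $K$ is rational (Cor.~\ref{cor:series}). Halle and
Nicaise expected this, and proved it for tamely ramified abelian varieties,
for potentially multiplicative reduction and for jacobians \cite{HN1,HN2}.

In \S\ref{sec:fil} we define a three step filtration on $\Phi_p$, and in
\S\ref{sec:bounds} we bound its successive quotients. The group theory that
this requires is collected in \S\ref{sec:groups}; it includes an answer to a
question of Xarles reported in \cite[\S4]{Ed}. The main argument is in
\S\ref{sec:theta}. There we expand a theta function defined over a ramified
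extension in powers of a uniformizer, and observe that the terms of the
expansion detect the values of Grothendieck's pairing. Since that pairing is
perfect \cite{Su}, products of few such terms separate the components that
we have to count, and Riemann--Roch bounds their number. The main theorem is
deduced in \S\ref{sec:main}.

\section{A filtration on $\Phi_p$.}\label{sec:fil}
N\'eron models commute with completion \cite[\S7.2]{BLR}, so we assume from
now on that $D$ is complete. Note that $k$ is algebraically closed.

We first recall the norm argument of \cite[Thm.~1]{ELL}. Let $K'/K$ be a
finite Galois extension. The Weil restriction to $D$ of the identity component
of the N\'eron model of $A_{K'}$ is smooth with connected fibres. By the
N\'eron mapping property the norm extends to a morphism from it to $A^0$.
Hence the norm induces a map $\Phi(A_{K'})\to\Phi$. Its two composites with
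the natural map $\Phi\to\Phi(A_{K'})$ are multiplication by $[K':K]$ and the
sum over $\Gal(K'/K)$. So $[K':K]$ kills the kernel of $\Phi\to\Phi(A_{K'})$,
and
\begin{equation}\label{eq:tame}
\Phi_p=\Phi_p(A_{K'})^{\Gal(K'/K)}\qquad\text{if }p\nmid[K':K].
\end{equation}

Let $L$ be the smallest extension of $K$ in a separable closure over which
$A_K$ has semi-stable reduction. It is Galois and totally ramified. We write
$e$ for its degree, $R$ for its ring of integers, $\varpi$ for a uniformizer,
$G$ for its Galois group and $P$ for the Sylow $p$-subgroup of $G$. Put
$\Ktame:=L^P$, and let $\ttame$, $\atame$, $\utame$ be the three ranks of
$A_K$ over $\Ktame$. Let $B$ be the N\'eron model of $A_L$. Its $B_k^0$ is an
extension of an abelian variety $C_k$ by a torus $T_k$, and $G$ acts on all
three. For a subgroup $H$ of $G$ put $N_H:=\sum_{\sigma\in H}\sigma$. The
toric and abelian ranks of $N_HB^0_k$ are those of $A_K$ over $L^H$, as one
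sees on $l$-adic Tate modules \cite[\S\S2, 4]{Gr}.

Let $\Bhat$ be the kernel of $B(R)\to B(k)$, and define
$$
\Psi:=\text{the image of $\Bhat^G\subset A_K(K)$ in }\Phi .
$$
As $\Bhat$ is a $\Z_p$-module, $\Psi$ is contained in $\Phi_p$. By the norm
argument, $\Psi$ is a quotient of the Tate cohomology group $\Hhat^0(G,\Bhat)$.

To study $\Phi_p/\Psi$ we use rigid uniformization, as in \cite{BX}. There are
a semi-abelian variety $E$ over $K$ with toric part $T$, a lattice
$M\subset E(L)$ stable under $G$, and an $\Aut(\Kbar/K)$-equivariant
isomorphism $A_K(\Kbar)=E(\Kbar)/M$, where $\Kbar$ is an algebraic closure of
$L$. The group $E_L$ extends to an extension $\cE$ of an abelian scheme over
$R$ by a torus, with the same formal completion as $B^0$. If $\Rbar$ is the
ring of integers of $\Kbar$, then $E(\Kbar)=\cE(\Rbar)+T(\Kbar)$ and
$E(\Kbar)/\cE(\Rbar)=M\otimes\Q$. The rank of $M^H$ is the toric rank over
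$L^H$. See \cite[\S1]{BX} and \cite[\S\S2, 3]{HN1}.

Let $Q$ be the quotient of $A_K(\Kbar)$ by the kernel of
$B^0(\Rbar)\to B^0(k)$. We have an exact sequence of divisible groups
$$
0\to B^0(k)\to Q\to M\otimes\Q/\Z\to0 .
$$
Passing to $p$-adic Tate modules gives an exact sequence of $\Z_p$-lattices
\begin{equation}\label{eq:Y}
0\to Y_0\to Y\to M\otimes\Z_p\to0 ,
\end{equation}
with $Q[p^\infty]=Y\otimes\Q_p/\Z_p$. Here $Y_0$ is also the Tate module of
$C_k(k)$, since $T_k(k)$ is uniquely $p$-divisible. If
$\sigma\in\Aut(\Kbar/L)$, the decomposition of $E(\Kbar)$ shows that
$(\sigma-1)Q\subset T_k(k)$. So $\sigma$ acts trivially on $Q[p^\infty]$, and
(\ref{eq:Y}) is a sequence of $G$-modules.

Let $Z=A_K(K)/\Bhat^G$ be the image of $A_K(K)$ in $Q$. It maps onto
$\Phi/\Psi$. It contains the divisible group $N_GB^0(k)$, because
$B^0(R)\to B^0(k)$ is surjective. Every element of $Z$ has a non-zero multiple
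in $B^0(k)^G$, hence one in $N_GB^0(k)$. So $Z$ is the direct sum of
$N_GB^0(k)$ and a torsion group. The first summand has trivial image in the
finite group $\Phi/\Psi$, and therefore $Z[p^\infty]$ maps onto $\Phi_p/\Psi$.
We define
\begin{equation}\label{eq:fil}
\Phi_p\supset\Phi_p^1\supset\Psi\supset0
\end{equation}
by letting $\Phi^1_p/\Psi$ be the image of $Z\cap(Y^G\otimes\Q_p/\Z_p)$.

\section{Bounds on $\Phi_p$.}\label{sec:bounds}
The notation is that of \S\ref{sec:fil}. We measure finite groups by the
invariant used in \cite{Ed}.

\begin{definition}
For a prime $l$ and a finite group $H\cong\bigoplus_i\Z/l^{a_i}\Z$, put
$\delta_l(H):=\sum_i(l^{a_i}-1)$. We call $A_K$ \emph{potentially ordinary} if
the abelian variety $C_k$ is ordinary; the case $C_k=0$ is included.
\end{definition}

Clearly $|H|\leq2^{\delta_l(H)}$, and $\delta_l$ does not increase when $H$ is
replaced by a subquotient.

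\begin{theorem}\label{thm:bounds}
The filtration (\ref{eq:fil}) has the following properties.
\begin{enumerate}
\item The group $\Phi_p^1/\Psi$ is generated by $t$ elements.
\item $\delta_p(\Phi_p/\Phi^1_p)\leq\utame$.
\item If $A_K$ is potentially ordinary, then $\delta_p(\Psi)\leq\utame$.
\item Suppose that $A_K$ carries an ample line bundle $\cL$ with $h^0(\cL)=1$,
and that $\Psi$ is generated by $r$ elements. Then $|\Psi|\leq(2r+3)^u$.
\end{enumerate}
\end{theorem}

If $r$ is minimal then $p^r\leq|\Psi|$, so part~4 bounds both $r$ and $|\Psi|$
in terms of $u$. Its proof occupies \S\ref{sec:theta}.

\begin{proof}[Proof of parts 1, 2 and 3]
The group $Y_0^G\otimes\Q_p/\Z_p$ lies in $N_GB^0(k)$, so it is contained in
$Z$ and has trivial image in $\Phi/\Psi$. Hence $\Phi_p^1/\Psi$ is a finite
subquotient of $(Y^G/Y_0^G)\otimes\Q_p/\Z_p$. By (\ref{eq:Y}) the rank of
$Y^G/Y_0^G$ is $\rank M^G=t$. This proves part~1.

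The group $\Phi_p/\Phi_p^1$ is a subquotient of
$$
(Y\otimes\Q_p/\Z_p)^G/(Y^G\otimes\Q_p/\Z_p)=\rH^1(G,Y).
$$
By Thm.~\ref{thm:xarles} its $\delta_p$ is at most the rank of $Y/Y^P$. The
rank of $M/M^P$ is $\dim T_k-\ttame$. The rank of $Y_0/Y_0^P$ is the $p$-rank
of the abelian variety $C_k/N_PC_k$, so it is at most $\dim C_k-\atame$. The
sum of these two numbers is $\utame$, which proves part~2.

Suppose that $C_k$ is ordinary. The formal group of $B_k^0$ is then of
multiplicative type. Hence the formal group of $B^0$ is a split formal torus
over $R$, and its cocharacter module $X$, a $\Z_p$-lattice of rank $g$, is that
of its special fibre. In particular $\rank X^P=\dim N_PB^0_k=g-\utame$, and
$\Bhat=(1+\varpi R)\otimes_{\Z_p}X$ as $G$-modules. Consider the exact sequence
$$
0\to R^*\otimes_\Z X\to L^*\otimes_\Z X\to X\to0 .
$$
As $k$ is algebraically closed, $L^*$ is cohomologically trivial
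\cite[X, \S7]{Se}. So is $L^*\otimes_\Z X$, because $X$ is torsion free
\cite[IX, \S5]{Se}. The kernel of the natural surjection
$R^*\otimes_\Z X\to\Bhat$ is uniquely $p$-divisible, since $k^*$ and $\Z_p/\Z$
are. It follows that
$$
\Hhat^0(G,\Bhat)\subset\Hhat^0(P,\Bhat)\cong\Hhat^{-1}(P,X).
$$
The last group is dual to $\rH^1(P,X^\vee)$, with $X^\vee$ the dual lattice.
Since $\Psi$ is a quotient of the first group, Thm.~\ref{thm:xarles} gives
part~3.
\end{proof}

\section{Some group theory.}\label{sec:groups}
In this section $l$ is any prime, a lattice is a free $\Z_l$-module of finite
rank, and the notation of the other sections is not in force. The next theorem
extends to all finite groups the bound proved for cyclic groups in
\cite[\S4]{Ed}. The question whether this is possible is attributed there to
Xarles.

\begin{theorem}\label{thm:xarles}
Let a finite group $G$ act on a lattice $M$, and let $P$ be a Sylow
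$l$-subgroup of $G$. Then $\delta_l(\rH^1(G,M))\leq\rank M-\rank M^P$.
\end{theorem}

For lattices $Y\subset Y'$ of the same rank we put
$\mu(Y,Y'):=\rank Y+\delta_l(Y'/Y)$. For a finite group $H$ we put
$\varepsilon_H:=|H|^{-1}\sum_{\sigma\in H}\sigma$.

\begin{lemma}\label{lem:step}
Let a group $H$ of order $l$ act on a pair of lattices $Y\subset Y'$ of the
same rank. Then $\mu(Y^H,\varepsilon_HY')\leq\mu(Y,Y')$.
\end{lemma}

\begin{proof}
Choose a basis $(y_i)$ of $Y'$ such that $(l^{a_i}y_i)$ is a basis of $Y$. For
$j\geq0$ let $n_j$ be the number of $i$ with $a_i\geq j$. Then
$$
\mu(Y,Y')=\sum_{j\geq0}w_jn_j,\qquad w_0=1,\quad w_j=l^j-l^{j-1}\ \ (j\geq1).
$$
Let $b_j$ be the corresponding numbers for $Y^H\subset\varepsilon_HY'$. Let
$S_j$ be the image of $Y\cap l^jY'$ in $Y/lY$, and let
$E_j:=Y'/(lY'+(Y'\cap l^{1-j}Y))$. These are $\F_l[H]$-modules. Using the
basis one sees that both have dimension $n_j$, and that for $j\geq1$
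multiplication by $l^{1-j}$ on $Y\cap l^{j-1}Y'$ induces an exact sequence
\begin{equation}\label{eq:SE}
0\to S_j\to S_{j-1}\to E_{j-1}\to E_j\to0 .
\end{equation}
Put $N:=l\varepsilon_H$, $\rho_j:=\dim NS_j$ and $\phi_j:=\dim NE_j$. For a
generator of $H$ acting on $S_j$, the number of Jordan blocks is $\dim S_j^H$
and the number of blocks of size $l$ is $\rho_j$. Hence
$\dim S_j^H\leq n_j-(l-1)\rho_j$. As $Y^H/lY^H$ embeds in $S_0^H$, we get
\begin{equation}\label{eq:b0}
b_0\leq n_0-(l-1)\rho_0 .
\end{equation}

Let $j\geq1$. Then $b_j$ is the dimension of the image $S'$ of
$Y^H\cap l^{j-1}NY'$ in $Y/lY$. This image lies in $S_{j-1}^H$. The middle map
of (\ref{eq:SE}) sends $S'$ into the kernel of the surjection
$NE_{j-1}\to NE_j$, and its kernel on $S'$ lies in $S_j^H$. Therefore
\begin{equation}\label{eq:bj}
b_j\leq n_j-(l-1)\rho_j+\phi_{j-1}-\phi_j .
\end{equation}

Now replace $Y\subset Y'$ by the dual pair $(Y')^\vee\subset Y^\vee$. This
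replaces $S_j$ and $E_j$ by the duals of $E_j$ and $S_j$, and the pair
$Y^H\subset\varepsilon_HY'$ by its dual. So (\ref{eq:b0}) and (\ref{eq:bj})
also hold with $\rho$ and $\phi$ interchanged. Adding the two versions and
writing $\beta_j:=\rho_j+\phi_j$, we find
$$
2(b_0-n_0)\leq-(l-1)\beta_0,\qquad
2(b_j-n_j)\leq\beta_{j-1}-l\beta_j\quad(j\geq1).
$$
We have $w_1=l-1$, and $w_{j+1}=lw_j$ for $j\geq1$. Thus the right hand sides,
weighted by the $w_j$, add up to zero.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:xarles}]
Restriction embeds $\rH^1(G,M)$ in $\rH^1(P,M)$. A system of $s$ generators of
the latter group defines an extension of $P$-lattices
$0\to M\to Y\to\Z_l^s\to0$, with trivial action on $\Z_l^s$, such that
$\rH^1(P,M)$ is the cokernel of $Y^P\to\Z_l^s$. The surjection $Y\to\Z_l^s$
factors through $\varepsilon_PY$. So $\rH^1(P,M)$ is a quotient of
$\varepsilon_PY/Y^P$.

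Choose normal subgroups $1=P_0\subset\cdots\subset P_m=P$ with successive
quotients of order $l$. Apply Lemma~\ref{lem:step} to the action of
$P_{i+1}/P_i$ on $Y^{P_i}\subset\varepsilon_{P_i}Y$, for each $i$. This gives
$\mu(Y^P,\varepsilon_PY)\leq\mu(Y,Y)=\rank Y$, that is,
$$
\delta_l(\varepsilon_PY/Y^P)\leq\rank Y-\rank Y^P=\rank M-\rank M^P .
$$
\end{proof}

The next lemma combines the last two lemmas of \cite[\S4]{Ed}. We include a
proof because of Remark~\ref{rmk:lex}.

\begin{lemma}\label{lem:ext}
Let $H\cong\bigoplus_i\Z/l^{m_i}\Z$ be finite, with $m_1\geq m_2\geq\cdots$.
Suppose that $H$ has a three step filtration in which one successive quotient
is generated by $t$ elements, and let $H'$ and $H''$ be the other two. Then
$$
\prod_{i>t}l^{m_i}\leq|H'|\,|H''|\qquad\text{and}\qquad
\sum_{i>t}F_l(m_i)\leq\delta_l(H')+\delta_l(H'').
$$
\end{lemma}

\begin{proof}
Let $\overline H$ be the quotient of $H$ by lifts of the $t$ generators, and
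let $n_1\geq n_2\geq\cdots$ be its exponents. For every $j$ the kernel of
$l^jH\to l^j\overline H$ is generated by $t$ elements, so $n_i\geq m_{i+t}$.
After replacing $H'$ and $H''$ by quotients, $\overline H$ is an extension of
one of them by the other. This gives the first inequality.

Let $(n_i')$ and $(n_i'')$ be the exponents of $H'$ and $H''$, in decreasing
order. The largest order of a subgroup of $\overline H$ with $j$ generators is
$l^{n_1+\cdots+n_j}$. Subgroups and quotients of such a subgroup also have $j$
generators. Hence $\sum_{i\leq j}n_i\leq\sum_{i\leq j}(n_i'+n_i'')$, with
equality for large $j$. The function $F_l$ is increasing and convex, as
$F_l(m)-F_l(m-1)=(l-1)l^{\lceil m/2\rceil-1}$. Karamata's inequality now gives
$$
\sum_{i>t}F_l(m_i)\leq\sum_iF_l(n_i)\leq\sum_iF_l(n_i'+n_i'')
\leq\sum_i(l^{n_i'}+l^{n_i''}-2).
$$
\end{proof}

\begin{remark}\label{rmk:lex}
Lemma~4.3 in the arXiv version of \cite{Ed} asserts that $\delta_l$ is
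increasing for the lexicographic order on the partitions of an integer. One
needs the dominance order instead: the partitions $(3,1^7)$ and $(2^5)$ have
$\delta_2$ equal to $14$ and $15$. This does not affect \cite[Cor.~3.4]{Ed},
which we use in \S\ref{sec:main}. The group theory needed for that corollary
is the monotonicity of $\delta_l$ under quotients and the cyclic case of
Thm.~\ref{thm:xarles}.
\end{remark}

\section{Separating components by theta functions.}\label{sec:theta}
We now prove part~4 of Thm.~\ref{thm:bounds}, in the notation of
\S\ref{sec:fil}. We will attach to the elements of $\Psi$ linearly independent
sections of a single line bundle. The principle of counting patterns by the
linear independence of products is that of R\'onyai, Babai and Ganapathy
\cite{RBG}.

Let $A'_K$ be the dual of $A_K$ and $\Phi'$ its group of components. For
$y\in A'_K(K)$ let $\cP_y$ be the corresponding line bundle on $A_K$. Since
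$k$ is perfect, Grothendieck's pairing
\begin{equation}\label{eq:pairing}
\langle\cdot,\cdot\rangle\colon\Phi\times\Phi'\to\Q/\Z
\end{equation}
of \cite[\S1.2]{Gr} is perfect. This is due to B\'egueri \cite{Be} when $K$
has characteristic zero and to Suzuki \cite{Su} in general.

The scheme $B^0$ is regular and its special fibre is integral. So every line
bundle $\cM$ on $A_L$ extends to a line bundle $\Mbar$ on $B^0$, and two
extensions differ by multiplication by a power of $\varpi$. For $x\in B^0(R)$,
the lattice $x^*\Mbar$ defines a valuation $v$ on the fibre of $\cM$ at $x$.
We normalize it by $v(\varpi\xi)=v(\xi)+1$, generators of the lattice having
valuation $0$.

Let $\Gamma:=A_K(K)\cap B^0(R)$. This group contains $A^0(D)$ and $\Bhat^G$.
Suppose that $\cM$ is defined over $K$. We then always choose $\Mbar$ so that
its fibre along the zero section has a $K$-rational generator. For
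$x\in\Gamma$, the valuations of the non-zero $K$-rational vectors in the fibre
at $x$ form one class
$$
q_\cM(x)\in\Z/e\Z .
$$
This class does not depend on the choice of $\Mbar$, and it is additive
in~$\cM$.

\begin{lemma}\label{lem:q}
Let $x\in\Gamma$.
\begin{enumerate}
\item For $\cM$ a line bundle on $A_K$, the class $q_\cM(x)$ depends only on
the image of $x$ in $\Phi$.
\item For $y\in A'_K(K)$ we have $q_{\cP_y}(x)/e=\pm\langle x,y\rangle$, with
a sign that depends only on conventions.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U$ be the open subscheme of $A$ obtained by removing the components of
$A_k$ that $x$ does not meet. The N\'eron mapping property gives
$h\colon U_R\to B^0$. Extend $\cM$ to a line bundle $\cM_U$ on $U$. As $U_R$
is smooth over $R$ with integral special fibre, there is an integer $j$ with
$\cM_U\otimes_DR=\varpi^jh^*\Mbar$. For any $x'\in U(D)$, a generator of
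$(x')^*\cM_U$ is $K$-rational and has valuation $j$. This proves part~1.

Represent $\cP_y$ by a divisor $\Delta$ on $A_K$ whose support avoids $0$ and
$x$. Let $\nu_K$ and $\nu_L$ be N\'eron's local symbols of $\Delta$ and
$(x)-(0)$, for the normalized valuations of $K$ and $L$. We use three known
facts. First, $\nu_L=e\nu_K$. Second, on rational points a N\'eron function of
$\Delta$ is the intersection number with the closure of $\Delta$ in the
N\'eron model, plus a term that depends only on the component
\cite[Ch.~11, \S5]{La}. Third, $\nu_K\equiv\pm\langle x,y\rangle$ modulo $\Z$
\cite[Thm.~4.4]{BL}.

Let $\overline\Delta$ be the closure of $\Delta_L$ in $B^0$. Since $x$ and $0$
both lie in $B^0(R)$, the second fact gives
$\nu_L=(\overline\Delta\cdot x)-(\overline\Delta\cdot0)$. This is the
difference of the valuations at $x$ and at $0$ of the canonical section of
$\mathcal O(\Delta)$, which is $K$-rational. Hence
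$\nu_L\equiv q_{\cP_y}(x)$ modulo $e$.
\end{proof}

For $\cM$ on $A_K$ we have
$\rH^0(A_L,\cM_L)=\bigoplus_{i=0}^{e-1}\varpi^i\rH^0(A_K,\cM)$. We write
$s=\sum_is^{(i)}$ for the corresponding decomposition of a section, and we
read the index $i$ modulo~$e$. If $L/K$ is wildly ramified, the terms of a
section over $B^0$ need not extend to $B^0$. They are, however, integral at
rational points.

\begin{lemma}\label{lem:extract}
Let $\cM$ be a line bundle on $A_K$, let $s\in\rH^0(B^0,\Mbar)$ and let
$x\in\Gamma$. Then every $s^{(i)}(x)$ lies in $x^*\Mbar$, and modulo $\varpi$
we have
$$
s^{(i)}(x)\equiv
\begin{cases}s(x)&\text{if }i=-q_\cM(x),\\0&\text{otherwise.}\end{cases}
$$
\end{lemma}

\begin{proof}
If $s^{(i)}(x)$ is not zero, its valuation is congruent to $i+q_\cM(x)$ modulo
$e$. So the non-zero terms have distinct valuations, and the least of these is
$v(s(x))\geq0$. Only the term with $i=-q_\cM(x)$ can have valuation~$0$.
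\end{proof}

\begin{lemma}\label{lem:unit}
Let $\cL$ be an ample line bundle on $A_K$, let $y\in A'_K(K)$ and put
$\cM:=\cL^2\otimes\cP_y$. Then $\Mbar$ has a section which does not vanish at
the origin of $B^0_k$. The same holds for some translate of $\cL_L$ in place
of $\cM$.
\end{lemma}

\begin{proof}
Let $\Theta$ and $\Theta'$ be the closures in $B^0$ of effective divisors on
$A_L$ belonging to $\cL$ and to $\cL\otimes\cP_y$. Neither contains $B_k^0$.
So there is a $b\in B^0(R)$ such that the reduction of $b$ is not on $\Theta$
and that of $-b$ is not on $\Theta'$. Let $\tau_b$ denote translation by $b$.
The divisors $\tau_b^*\Theta$ and $\tau_b^*\Theta+\tau_{-b}^*\Theta'$ avoid the
origin of $B^0_k$. By the theorem of the square, the second one belongs
to~$\Mbar$.
\end{proof}

\begin{proof}[Proof of part 4 of Thm.~\ref{thm:bounds}]
Since (\ref{eq:pairing}) is perfect, there are $y_1,\ldots,y_r$ in $A'_K(K)$
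such that the characters $\langle\cdot,y_j\rangle$ generate
$\Hom(\Psi,\Q/\Z)$. Put $y_0:=0$. For $0\leq j\leq r$ put
$\cM_j:=\cL^2\otimes\cP_{y_j}$ and $q_j:=q_{\cM_j}$. By Lemma~\ref{lem:q} the
$q_j$ are functions on $\Psi$, and $(q_j-q_0)/e=\pm\langle\cdot,y_j\rangle$.
So $q_0,\ldots,q_r$ separate the elements of $\Psi$.

Lemma~\ref{lem:unit} provides sections $s_j$ of $\Mbar_j$ which do not vanish
at the origin of $B_k^0$. Choose $n\in\{2r+2,2r+3\}$ prime to $p$. If $n=2r+2$,
let $\cM'$ be trivial and let $s'=1$. Otherwise let $\cM'$ and $s'$ be a
translate of $\cL_L$ and a section as in Lemma~\ref{lem:unit}. The line bundle
$\cM:=\cM'\otimes\bigotimes_j\cM_j$ on $A_L$ is algebraically equivalent to
$\cL^n$. We extend it to $B^0$ by the tensor product of the chosen extensions.
Define sections of $\cM$ by
$$
S:=s'\prod_{j=0}^rs_j,\qquad
S_\psi:=s'\prod_{j=0}^rs_j^{(-q_j(\psi))}\quad(\psi\in\Psi).
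$$
Let $x\in\Gamma$ have image $\phi\in\Psi$. By Lemma~\ref{lem:extract} the
vector $S_\psi(x)$ lies in $x^*\Mbar$, and modulo $\varpi$
\begin{equation}\label{eq:delta}
S_\psi(x)\equiv
\begin{cases}S(x)&\text{if }\phi=\psi,\\0&\text{if }\phi\neq\psi.\end{cases}
\end{equation}
Evaluating at points of $\Bhat^G$ already shows that the $S_\psi$ are linearly
independent, so that $|\Psi|\leq h^0(\cM)=n^g$. To replace $g$ by $u$ we use a
theta group \cite[\S23]{Mu}.

The group $A^0(D)[n]\cong A^0_k(k)[n]$ has order $n^{2a+t}$. The commutator
pairing of $\cM$ on $A_L[n]$ is the Weil pairing attached to $\cL$. By the
orthogonality theorem \cite[Thm.~2.4]{Gr}, the toric part of $A^0(D)[n]$,
which has order $n^t$, is orthogonal to all of $A^0(D)[n]$. So a maximal
isotropic subgroup $\Lambda$ of $A^0(D)[n]$ has order at least $n^{a+t}$.

For $z\in\Lambda$ the line bundles $\tau_z^*\Mbar$ and $\Mbar$ are isomorphic,
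because their generic fibres are. These isomorphisms form a central extension
of $\Lambda$ by $R^*$. It is commutative since $\Lambda$ is isotropic, and it
splits since $R^*$ is $n$-divisible. Thus the translation action of $\Lambda$
on $B^0$ lifts to $\Mbar$. For a character $\chi\colon\Lambda\to R^*$ let
$\varepsilon_\chi$ be the corresponding idempotent. It lies in $R[\Lambda]$,
as $p\nmid n$. By descent, $\varepsilon_\chi\rH^0(A_L,\cM)$ is the space of
sections of an ample line bundle on $A_L/\Lambda$ whose pullback is $\cM$.
Riemann--Roch gives
$$
\dim_L\varepsilon_\chi\rH^0(A_L,\cM)=n^g/|\Lambda|\leq n^u .
$$

The $\varepsilon_\chi S$ are sections over $B^0$ with sum $S$. So we can fix a
$\chi$ such that $\varepsilon_\chi S$ does not vanish at the origin of $B_k^0$.
For each $\phi\in\Psi$ choose $x_\phi\in\Bhat^G$ with image $\phi$. As $x_\phi$
reduces to the origin of $B^0_k$, the vector $(\varepsilon_\chi S)(x_\phi)$
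generates $x_\phi^*\Mbar$. The points $x_\phi+z$, with $z\in\Lambda$, all lie
in $\Gamma$ and have image $\phi$. Applying (\ref{eq:delta}) at these points,
we find that the matrix
$$
\left(\frac{(\varepsilon_\chi S_\psi)(x_\phi)}
{(\varepsilon_\chi S)(x_\phi)}\right)_{\phi,\psi\in\Psi}
$$
has entries in $R$ and is the identity modulo $\varpi$. Hence the
$\varepsilon_\chi S_\psi$ are linearly independent over $L$, and
$|\Psi|\leq n^u\leq(2r+3)^u$.
\end{proof}

\section{Bounds on the whole of $\Phi$.}\label{sec:main}
We can now prove the results announced in the introduction. Put $c(0):=1$ and
$c(w):=(256\,w\log_2(2w))^w$ for integers $w\geq1$.

\begin{theorem}\label{thm:main}
Let $D$ be a strictly henselian discrete valuation ring with perfect residue
field of characteristic $p>0$. Let $A_K$ be an abelian variety over its
fraction field, of toric rank $t$ and unipotent rank $u$, and let $\utame$ be
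as in \S\ref{sec:fil}. For every prime $l$ write
$\Phi_l\cong\bigoplus_i\Z/l^{m_{l,i}}\Z$ with $m_{l,1}\geq m_{l,2}\geq\cdots$.
\begin{enumerate}
\item We have
$$
\prod_l\prod_{i>t}l^{m_{l,i}}\leq4^{u-\utame}c(\utame)\leq c(u),
$$
where $l$ runs through all primes. In particular $|\Phi|\leq c(u)$ if $t=0$.
\item If $A_K$ is potentially ordinary, then
$$
u\geq\sum_l\sum_{i>t}\left(
\frac{l^{\lfloor m_{l,i}/2\rfloor}+l^{\lceil m_{l,i}/2\rceil}}{2}-1\right),
$$
where again $l$ runs through all primes, $p$ included.
\end{enumerate}
\end{theorem}

For $d$ prime to $p$, let $K(d)$ be the extension of $K$ of degree $d$. Let
$\Phi(d)$ and $t(d)$ be the group of components and the toric rank of $A_K$
over $K(d)$.

\begin{corollary}\label{cor:series}
There is an integer $e_0$ prime to $p$ such that, for all $d$ prime to $p$,
$$
|\Phi(d)|=(d/d_0)^{t(d_0)}\,|\Phi(d_0)|,\qquad\text{where }d_0=\gcd(d,e_0).
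$$
Hence the series $\sum_{p\nmid d}|\Phi(d)|\,T^d$ is a rational function of $T$,
with a pole of order $\ttame+1$ at $T=1$.
\end{corollary}

We need Zarhin's trick \cite{Za}, in a form that gives a line bundle over $K$
and not only a polarization.

\begin{lemma}\label{lem:zarhin}
The abelian variety $(A_K\times A'_K)^4$ carries an ample line bundle $\cL$
with $h^0(\cL)=1$.
\end{lemma}

\begin{proof}
Let $\cM$ be ample on $A_K$, with polarization $\lambda$. Choose an integer
$d\geq1$ such that $\nu:=d\lambda^{-1}$ is an isogeny $A'_K\to A_K$. Then
$\nu^*\cM$ has polarization $\lambda':=d\nu$, and $\lambda'\lambda=d^2$. By
the four squares theorem there is an integral $4\times4$ matrix $\alpha$ with
$\alpha^{\rm T}\alpha=\alpha\alpha^{\rm T}=d^2-1$. On $A_K^4\times(A'_K)^4$, let
$\cL$ be the tensor product of $\cM^{\boxtimes4}\boxtimes(\nu^*\cM)^{\boxtimes4}$
with the pullback of the Poincar\'e bundle under $\alpha\times1$. The morphism
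to the dual defined by $\cL$ is
$$
\begin{pmatrix}\lambda&\alpha^{\rm T}\\ \alpha&\lambda'\end{pmatrix},
\qquad\text{with inverse}\qquad
\begin{pmatrix}\lambda'&-\alpha^{\rm T}\\-\alpha&\lambda\end{pmatrix}.
$$
Its pullback to $A_K^8$ under $1\times\lambda$ is $\lambda$ times the positive
definite matrix
$\bigl(\begin{smallmatrix}1&\alpha^{\rm T}\\ \alpha&d^2\end{smallmatrix}\bigr)$.
So $\cL$ is ample and defines a principal polarization.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:main}]
Put $w:=\utame$. We start with the primes $l\neq p$. By \cite[Cor.~3.4]{Ed}
there are filtrations $\Phi_l\supset\Phi_l^1\supset\Phi_l^3\supset0$ such that
$\Phi_l^3$ is generated by $t$ elements and
$$
\sum_{l\neq p}\bigl(\delta_l(\Phi_l/\Phi_l^1)+\delta_l(\Phi_l^1/\Phi_l^3)\bigr)
\leq2(\ttame-t)+2(\atame-a)=2(u-w).
$$
Lemma~\ref{lem:ext} turns this into
\begin{equation}\label{eq:primeto}
\sum_{l\neq p}\sum_{i>t}F_l(m_{l,i})\leq2(u-w),\qquad
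\prod_{l\neq p}\prod_{i>t}l^{m_{l,i}}\leq4^{u-w}.
\end{equation}

If $A_K$ is potentially ordinary, then parts 1, 2 and 3 of
Thm.~\ref{thm:bounds} and Lemma~\ref{lem:ext} give
$\sum_{i>t}F_p(m_{p,i})\leq2w$. Adding this to the first inequality of
(\ref{eq:primeto}) proves part~2.

For part~1 it remains to show that $\Pi:=\prod_{i>t}p^{m_{p,i}}$ is at most
$c(w)$. Let $J:=(A_K\times A'_K)^4$. It is isogenous to $A_K^8$, so it has the
same fields $L$ and $\Ktame$, toric rank $8t$ over $K$, and unipotent rank $8w$
over $\Ktame$. As (\ref{eq:pairing}) is perfect, $\Phi'\cong\Phi$, and so
$\Phi(J)\cong\Phi^8$. Parts 1 and 2 of Thm.~\ref{thm:bounds} for $J$, together
with Lemma~\ref{lem:ext}, give
$$
\Pi^8\leq2^{8w}\,|\Psi(J)| .
$$
By (\ref{eq:tame}), the group $\Psi(J)$ embeds in $\Psi(J_{\Ktame})$. Let $r$
be the minimal number of generators of the latter group, and put $n:=2r+3$.
Lemma~\ref{lem:zarhin} allows us to apply part~4 of Thm.~\ref{thm:bounds} over
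$\Ktame$. We obtain
$$
2^r\leq|\Psi(J_{\Ktame})|\leq n^{8w}.
$$
Hence $\Pi\leq(2n)^w$ and $n-16w\log_2n\leq3$.

If $w=0$ we are done. Otherwise put $\kappa:=\log_2(2w)\geq1$ and
$n_0:=128w\kappa$. Since $\log_2\kappa\leq\kappa-1/2$, we have
$\log_2n_0=6+\kappa+\log_2\kappa\leq15\kappa/2$. Therefore
$n_0-16w\log_2n_0\geq8w\kappa>3$. The function $x-16w\log_2x$ is increasing for
$x\geq24w$. So $n<n_0$, and $\Pi\leq(2n_0)^w=c(w)$.
\end{proof}

\begin{proof}[Proof of Cor.~\ref{cor:series}]
We first treat the $p$-part. For semi-stable reduction the group of components
is the cokernel of the monodromy pairing \cite[Thm.~11.5]{Gr}, and a field
extension multiplies that pairing by its degree. So
$\Phi_p(A_{LK(d)})\cong\Phi_p(A_L)$. By the norm argument of \S\ref{sec:fil},
$e\,|\Phi_p(A_L)|$ kills $\Phi_p(d)$. With Thm.~\ref{thm:main} this shows that
$|\Phi_p(d)|$ is bounded independently of $d$.

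By (\ref{eq:tame}) we can choose a multiple $e_0$ of $[\Ktame:K]$, prime to
$p$, for which $|\Phi_p(e_0)|$ is maximal, and then $\Phi_p(de_0)=\Phi_p(e_0)$
for all $d$. Take invariants under $\Gal(K(de_0)/K(d))$. The image of this
group in $\Gal(K(e_0)/K)$ is $\Gal(K(e_0)/K(d_0))$, so (\ref{eq:tame}) gives
$\Phi_p(d)=\Phi_p(d_0)$.

Now let $l\neq p$. Let $U$ be the module of invariants of wild inertia in the
$l$-adic Tate module, and let $\sigma$ be a topological generator of tame
inertia. By Grothendieck's formula, $\Phi_l(d)$ is isomorphic to the torsion
subgroup of $U/(\sigma^d-1)U$; see \cite[\S2]{Ed}. Put $\gamma:=\sigma^{d_0}$
and $d':=d/d_0$. The eigenvalues of $\gamma$ are roots of unity of order
dividing $e_0/d_0$, which is prime to $d'$. For such an eigenvalue
$\zeta\neq1$, the sum $1+\zeta+\cdots+\zeta^{d'-1}$ is a unit. The eigenvalue
$1$ has multiplicity $t(d_0)$ on $(\gamma-1)U$. So the index of
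$(\gamma^{d'}-1)U$ in $(\gamma-1)U$ is the $l$-part of $(d')^{t(d_0)}$. This
index equals $|\Phi_l(d)|/|\Phi_l(d_0)|$, and the formula follows.

On each residue class modulo $pe_0$ that is prime to $p$, the coefficient
$|\Phi(d)|$ is thus a positive constant times $d^{t(d_0)}$. The largest exponent
that occurs is $t(e_0)=\ttame$. This gives the last assertion.
\end{proof}

\section{Further remarks and questions.}
Equality can hold in part~2 of Thm.~\ref{thm:main} with $\Phi$ a $p$-group.
Take $p=2$ and a product of $u$ non-trivial quadratic twists of Tate curves.
Each factor has reduction of some type ${\rm I}_n^*$, so it contributes
$\Z/4\Z$ or $(\Z/2\Z)^2$. In particular no bound better than $4^u$ is possible
in part~1.

The main question left is whether part~2 holds for all abelian varieties. By
Thm.~\ref{thm:bounds} the difficulty lies in $\Psi$, the contribution of the
formal group. The inequality $\delta_p(\Psi)\leq\utame$ does not extend. For
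an elliptic curve with potentially supersingular reduction we have $Y=0$,
hence $\Psi=\Phi_p$, and for $p=2$ this group can have order $4$. The argument
of \S\ref{section5dummy} spends a factor $\cL^2$ on each generator of $\Psi$,
and this is why it yields $u^{(1+o(1))u}$. We do not know a bound of the form
$C^u$. We have also not determined which $p$-groups allowed by part~2 occur
over a given ring $D$.

Finally, the classification in \cite{Ed} does not require $k$ to be perfect.
Our proof does, because Grothendieck's pairing can be degenerate over an
imperfect residue field \cite{BB}. The line bundles $\cP_y$ then no longer
separate the components, and we do not know whether Thm.~\ref{thm:main} remains
true.

\makeatletter
\@namedef{r@section5dummy}{{5}{}}
\AtEndDocument{\immediate\write\@auxout{\string\newlabel{section5dummy}{{5}{}}}}
\makeatother

\end{document}
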